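\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Maintheorem}{Theorem}
\renewcommand{\theMaintheorem}{\Alph{Maintheorem}}
\newtheorem*{Larsen}{Larsen's Conjecture}
\newtheorem*{PHJ}{PHJ}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title{Larsen's conjecture for abelian surfaces\\ and the polynomial Hales--Jewett theorem}
\author{Claude}
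\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Larsen conjectured that a non-zero abelian variety has infinite rank over every field that has finitely generated absolute Galois group and is not algebraic over a finite field. We prove this in dimensions one and two, in every characteristic, and more generally for every abelian variety that receives a non-constant map from an abelian cover of the projective line. The main tool is a polynomial Hales--Jewett theorem relative to an idempotent filter of Hilbert sets. As a corollary we obtain the genus one case of the Junker--Koenigsmann conjecture in every characteristic.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

The Mordell--Weil theorem, in the form given to it by Lang and N\'eron, says that the rational points of an abelian variety over a finitely generated field form a finitely generated group. The opposite behavior is expected over fields that are close to being separably closed. Closeness is measured by the absolute Galois group.

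\begin{Definition}
Let $K$ be a field.
\begin{enumerate}
\item[(a)] $K$ is \textbf{small} if, for every $n$, it has only finitely many separable extensions of degree $n$ in a fixed separable closure. This is the case if the absolute Galois group of $K$ is topologically finitely generated.
\item[(b)] $K$ is \textbf{locally finite} if it is algebraic over a finite field.
\item[(c)] The \textbf{rank} of an abelian variety $A$ over $K$ is $\dim_\Q A(K)\otimes\Q$.
\end{enumerate}
\end{Definition}

Frey and Jarden \cite{FJ74} proved that a non-zero abelian variety over an infinite finitely generated field acquires infinite rank over the fixed field of almost every finite tuple of Galois automorphisms. Larsen \cite{Lar03} asked whether there are any exceptional tuples. The question is now usually stated as follows.

\begin{Larsen}
Let $K$ be a field that is not locally finite and whose absolute Galois group is topologically finitely generated. Then every non-zero abelian variety over $K$ has infinite rank.
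\end{Larsen}

The strongest unconditional results known to us are due to Im and Larsen.

\begin{Theorem}[Im and Larsen]\label{thm:IL}
Larsen's Conjecture holds for $A/K$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\operatorname{char}K\neq2$ and the absolute Galois group of $K$ is procyclic \cite{IL08};
\item[(b)] $\operatorname{char}K\neq2$ and $A$ is an elliptic curve with rational $2$-torsion \cite{IL13};
\item[(c)] $\operatorname{char}K=0$ and $A$ is an elliptic curve \cite{IL25}.
\end{enumerate}
\end{Theorem}

Parts (b) and (c) rest on the Hales--Jewett theorem. One colors the elements of a field by their square classes, and a monochromatic line produces a point on a curve $y^2=\prod_j(x-\theta_j)$.

In this paper we complete the case of elliptic curves and settle the case of abelian surfaces.

\begin{Maintheorem}\label{thm:A}
Let $K$ be a small field, of any characteristic, that is not locally finite. Then every abelian variety of dimension $1$ or $2$ over $K$ has infinite rank. So does the Jacobian of every hyperelliptic curve over $K$.
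\end{Maintheorem}

Theorem~\ref{thm:A} is a special case of a result about a class of nilpotent covers of the line.

\begin{Definition}\label{def:adm}
Let $k$ be an algebraically closed field of characteristic $p\geq0$. A smooth connected projective curve $C$ over $k$ is \textbf{admissible} if there is a non-constant $x\in k(C)$ such that $k(C)$ lies in a compositum $L_0L_1\cdots L_r$ of finite Galois extensions of $k(x)$ with the following properties:
\begin{enumerate}
\item[(I)] $L_0$ is abelian, and its degree is not divisible by $p$;
\item[(II)] for $j\geq1$, the degree of $L_j$ is a power of $p$, and $L_j$ is ramified over at most one point of $\PP^1$.
\end{enumerate}
If $p=0$, only $L_0$ is present.
\end{Definition}

Every abelian cover of $\PP^1$ is admissible, whether or not it is tamely ramified (see Section~\ref{sec:abelian}). The Galois groups in (II) may have any nilpotency class.

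\begin{Maintheorem}\label{thm:B}
Let $K$ be a small field that is not locally finite and let $A$ be an abelian variety over $K$. Suppose that there is a non-constant morphism from an admissible curve over $\overline K$ to $A_{\overline K}$. Then $A$ has infinite rank over $K$.
\end{Maintheorem}

The hypothesis on $A$ is purely geometric: neither the curve nor the morphism has to be defined over $K$.

The filter formulation of one step of the proof follows the work of Johnson and Richter \cite{JR16} on the nilpotent polynomial Hales--Jewett theorem, which builds on \cite{BL03,SZZ09}. They let an idempotent filter carry the side conditions of a problem and look for polynomial configurations relative to that filter. Our side condition is arithmetic genericity in the sense of Hilbert's irreducibility theorem. Theorem~\ref{thm:C} below is a polynomial Hales--Jewett theorem relative to the resulting filter. This filter is translation invariant, so the localization is much simpler than in \cite{JR16}, and we need only the abelian theorem of Bergelson and Leibman \cite{BL99}. Polynomial configurations enter through wild ramification, where they replace the linear configurations of \cite{IL13}.

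Two further ingredients are borrowed. The coloring by power residue classes, and the strategy of finding points over a finite extension and taking their traces, are due to Im and Larsen \cite{IL13,IL25}. Lemma~\ref{lem:neron} is a variant of N\'eron's specialization argument \cite[\S11.1]{Ser97}.

We do not prove Larsen's Conjecture in full. In dimension at least three we obtain only the cases covered by Theorem~\ref{thm:B}; see Remark~\ref{rem:limit}.

\section{Idempotent filters of Hilbert sets}\label{sec:filters}

A filter $\HH$ on an abelian group is \textbf{idempotent} if $\{a: V-a\in\HH\}\in\HH$ for every $V\in\HH$. Every translation invariant filter is idempotent. We call a filter on a field $E$ \textbf{affine} if it contains all cofinite sets and is invariant under the maps $\xi\mapsto a\xi+b$ with $a\in E^\times$ and $b\in E$.

Let $K_0$ be an infinite finitely generated field and let $M_0/K_0$ be a finite Galois extension with group $\Gamma$. Fix a basis $\omega_1,\ldots,\omega_n$ of $M_0$ over $K_0$. For $\xi=\sum_i t_i\omega_i\in M_0$ with $t_i\in K_0$, put
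\[
t(\xi):=(t_1,\ldots,t_n)\in\Aff^n(M_0).
\]

\begin{Definition}
Let $W\subset\Aff^n_{M_0}$ be a non-empty open subscheme and let $Y\to W$ be a finite \'etale morphism with $Y$ connected. Define
\[
H(Y):=\{\xi\in M_0: t(\xi)\in W\text{ and the fiber of $Y$ over $t(\xi)$ is connected}\}.
\]
\end{Definition}

We use Hilbert's irreducibility theorem in the following form.

\begin{Theorem}[{\cite[Corollary 12.2.3 and Theorem 13.4.2]{FJ08}}]\label{thm:HIT}
Every finite intersection of sets of the form $H(Y)$ is non-empty.
\end{Theorem}

In the language of \cite{FJ08}, such an intersection contains the $K_0$-rational points of a separable Hilbert subset of $M_0^n$. These include a separable Hilbert subset of $K_0^n$, and $K_0$ is Hilbertian.

By Theorem~\ref{thm:HIT} the sets $H(Y)$ generate a filter on $M_0$. We call it the \textbf{Hilbert filter} of $M_0/K_0$.

\begin{Lemma}\label{lem:filter}
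Let $\HH$ be the Hilbert filter of $M_0/K_0$. Let $U\subset\Aff^1_{M_0}$ be non-empty and open, and let $Z\to U$ be finite \'etale. Write $Z_\xi$ for the fiber over $\xi$, and $\sigma Z\to\sigma U$ for the conjugate cover by $\sigma\in\Gamma$.
\begin{enumerate}
\item[(a)] If $Z$ is connected, then $\{\xi\in U(M_0): Z_\xi\text{ is connected}\}\in\HH$.
\item[(b)] If $Z$ is geometrically connected, then the set of all $\xi\in U(M_0)$ for which the $M_0$-scheme $\prod_{\sigma\in\Gamma}(\sigma Z)_{\sigma\xi}$ is connected belongs to $\HH$.
\item[(c)] $\HH$ is affine. In particular, it is idempotent.
\end{enumerate}
\end{Lemma}

\begin{proof}
Consider the linear forms $X_\sigma:=\sum_i\sigma(\omega_i)T_i$ on $\Aff^n_{M_0}$. By the linear independence of automorphisms, $(X_\sigma)_{\sigma\in\Gamma}$ is a system of coordinates. Also, $X_\sigma(t(\xi))=\sigma\xi$.

In these coordinates, the set in (a) is $H(Z\times\Aff^{n-1})$ and the set in (b) is $H(\prod_\sigma\sigma Z)$. The latter product is connected because its factors are geometrically connected.

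Taking $Z=U$ in (a) shows that $\HH$ contains all cofinite sets. Finally, a map $\xi\mapsto a\xi+b$ with $a\neq0$ is induced by an affine automorphism of $\Aff^n$ defined over $K_0$. Pulling back covers along this automorphism permutes the sets $H(Y)$. This proves (c).
\end{proof}

\section{Connections to abelian covers of the line}\label{sec:abelian}

In this section we deduce Theorem~\ref{thm:A} from Theorem~\ref{thm:B}.

\begin{Lemma}\label{lem:abelian}
Let $k$ be algebraically closed. If $k(C)$ is a finite abelian extension of $k(x)$, then $C$ is admissible.
\end{Lemma}

\begin{proof}
We may assume that $p=\operatorname{char}k>0$. The field $k(C)$ is the compositum of an abelian extension of degree prime to $p$ and finitely many cyclic extensions of $p$-power degree. By Artin--Schreier--Witt theory, each of the latter is generated by the coordinates of a solution of $Fy-y=a$. Here $a\in W_e(k(x))$ is a Witt vector of some length $e$, and $F$ is the Frobenius map.

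For $\theta\in\PP^1(k)$, let $O_\theta$ be the ring of rational functions that are regular outside $\theta$. By partial fractions, $k(x)=\sum_\theta O_\theta$. We claim that
\[
W_e(k(x))=\sum_\theta W_e(O_\theta).
\]
Write the first coordinate of $a$ as a finite sum $\sum_\theta f_\theta$ with $f_\theta\in O_\theta$. Subtracting the Teichm\"uller lifts of the $f_\theta$ from $a$ leaves the Verschiebung of a vector of length $e-1$. The Verschiebung is additive, so the claim follows by induction on $e$.

Now write $a=\sum_\theta a_\theta$ with $a_\theta\in W_e(O_\theta)$. The equation $Fy-y=a_\theta$ defines a Galois extension of $p$-power degree that is unramified outside $\theta$. The compositum of these extensions contains the one defined by $a$.
\end{proof}

\begin{Proposition}
Theorem~\ref{thm:B} implies Theorem~\ref{thm:A}.
\end{Proposition}

\begin{proof}
Over $\overline K$, an elliptic or hyperelliptic curve has a morphism of degree $2$ to $\PP^1$. This morphism is separable, because the genus is positive. The curve is therefore admissible by Lemma~\ref{lem:abelian}, and it embeds in its Jacobian.

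An abelian surface over $\overline K$ is isogenous to a principally polarized one \cite[\S23]{Mum70}. By a theorem of Weil \cite{Wei57}, the latter is a product of two elliptic curves or the Jacobian of a smooth curve of genus $2$. In either case the original surface receives a non-constant morphism from an elliptic or hyperelliptic curve.
\end{proof}

Junker and Koenigsmann \cite{JK10} conjectured that, over an infinite field with finitely generated absolute Galois group, every smooth curve with a rational point has infinitely many rational points. For genus one and characteristic zero this was proved in \cite{IL25}.

\begin{Corollary}
Over an infinite small field $K$ of any characteristic, every smooth projective curve of genus one with a rational point has infinitely many rational points.
\end{Corollary}

\begin{proof}
If $K$ is not locally finite, apply Theorem~\ref{thm:A}. Otherwise the curve is defined over arbitrarily large finite subfields of $K$, and Hasse's bound applies.
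\end{proof}

\begin{Remark}\label{rem:limit}
Pirola \cite{Pir89} proved that a very general complex abelian variety of dimension at least three contains no hyperelliptic curve. So the deduction above does not extend to dimension three.
\end{Remark}

\section{Extending the polynomial Hales--Jewett theorem to the Hilbert filter}\label{sec:PHJ}

Write $[N]=\{1,\ldots,N\}$. We start from the theorem of Bergelson and Leibman \cite{BL99}; see \cite{BR26} for a recent survey of the surrounding theory.

\begin{PHJ}
For all positive integers $c,e,l$ there is an $N$ with the following property. For every $c$-coloring of the subsets of $[N]^e\times[l]$ there are $b\subset[N]^e\times[l]$ and a non-empty $\alpha\subset[N]$ such that $b\cap(\alpha^e\times[l])=\emptyset$ and the sets
\[
b,\quad b\cup(\alpha^e\times\{1\}),\quad\ldots,\quad b\cup(\alpha^e\times\{l\})
\]
have the same color.
\end{PHJ}

For a map $Q$ between abelian groups, let $\Delta_hQ(u):=Q(u+h)-Q(u)$. We call $Q$ a \textbf{polynomial map of degree at most $e$} if $\Delta_{h_0}\cdots\Delta_{h_e}Q=0$ for all $h_0,\ldots,h_e$. A field, when it is the domain of such a map, is regarded as an additive group. Sums of polynomial maps are polynomial, and so are their compositions with homomorphisms on either side. By the Leibniz rule, so are products of polynomial maps with values in a commutative ring.

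\begin{Maintheorem}[Relative PHJ]\label{thm:C}
Let $E$ be an infinite field and let $\HH$ be a translation invariant filter on $E$. Let $\G$ be an abelian group, let $\rho\colon\G\to E$ be a surjective homomorphism, and let $Q_1,\ldots,Q_l\colon E\to\G$ be polynomial maps with $Q_i(0)=0$. For each $d\in E^\times$ let a set $V_d\in\HH$ be given. Then for every finite coloring of $\G$ there are $d\in E^\times$ and $a\in\G$ such that $\rho(a)\in V_d$ and
\[
\{a+Q_1(d),\ldots,a+Q_l(d)\}
\]
is monochromatic.
\end{Maintheorem}

Thus the base point can be confined to a member of the idempotent filter on $\G$ generated by $\rho^{-1}\HH$, and this member may depend on $d$.

\begin{proof}
Let $c$ be the number of colors, let $e\geq1$ bound the degrees of the $Q_i$, and take $N$ from PHJ. Since $E$ is infinite, there are $d_1,\ldots,d_N\in E$ such that $d_\alpha:=\sum_{n\in\alpha}d_n\neq0$ for every non-empty $\alpha\subset[N]$. For $\beta\subset[N]$ put $\Delta_\beta:=\prod_{n\in\beta}\Delta_{d_n}$. Newton's formula gives
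\begin{equation}\label{eq:newton}
Q_i(d_\alpha)=\sum_{\beta\subset\alpha,\ 1\leq|\beta|\leq e}\Delta_\beta Q_i(0).
\end{equation}

For each $\beta$ with $1\leq|\beta|\leq e$, fix a tuple $\mathbf n_\beta\in[N]^e$ whose set of entries is $\beta$. Define $w\colon[N]^e\times[l]\to\G$ by $w(\mathbf n_\beta,i):=\Delta_\beta Q_i(0)$, and by $w:=0$ at all other points. For a subset $b$ let $w(b)$ be the sum of $w$ over $b$. Since $\mathbf n_\beta\in\alpha^e$ exactly when $\beta\subset\alpha$, formula \eqref{eq:newton} says that
\[
w(\alpha^e\times\{i\})=Q_i(d_\alpha).
\]

The finite intersection
\[
\bigcap_{\emptyset\neq\alpha\subset[N]}\ \ \bigcap_{b\subset[N]^e\times[l]}\big(V_{d_\alpha}-\rho(w(b))\big)
\]
belongs to $\HH$. Hence it contains $\rho(a_0)$ for some $a_0\in\G$. Give each subset $b$ the color of $a_0+w(b)$, and let $b$ and $\alpha$ be provided by PHJ. Then $a:=a_0+w(b)$ and $d:=d_\alpha$ are as required.
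\end{proof}

The next proposition is the form in which we use Theorem~\ref{thm:C}. Its first conclusion will split a tame cover and its second conclusion a wild one.

\begin{Proposition}\label{prop:values}
Let $E$ be an infinite field, let $\HH$ be an affine filter on $E$ and let $\theta_1,\ldots,\theta_r\in E$. Let $\chi$ be a homomorphism from $E^\times$ to a finite abelian group. Let $P$ be a polynomial map from $E$ to a finite abelian group $S$, with $P(0)=0$. Then every $V\in\HH$ contains an element $\xi\notin\{\theta_1,\ldots,\theta_r\}$ such that
\[
\chi(\xi-\theta_1)=\ldots=\chi(\xi-\theta_r)
\qquad\text{and}\qquad
P\Big(\frac1{\xi-\theta_j}\Big)=0\quad\text{for all }j.
\]
\end{Proposition}

\begin{proof}
We may remove $\theta_1,\ldots,\theta_r$ from $V$. Let $e\geq1$ bound the degree of $P$.

We first linearize $P$ in the standard way. Let $\Z[E]$ be the group ring of the additive group of $E$, with basis elements $\langle u\r\rangle$. Let $I$ be its augmentation ideal and put $B:=I/I^{e+1}$. The map
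\[
\iota\colon E\to B,\qquad \iota(d):=\langle d\rangle-\langle 0\rangle,
\]
is polynomial and vanishes at $0$. The ideal $I^{e+1}$ is additively spanned by the elements $\langle u\rangle\prod_{i=0}^e(\langle h_i\rangle-\langle0\rangle)$. So the linear extension to $\Z[E]$ of any polynomial map of degree at most $e$ vanishes on $I^{e+1}$. Applying this to $d\mapsto P(d/z)$, we obtain for each $z\in E^\times$ a homomorphism $\Lambda_z\colon B\to S$ with
\[
\Lambda_z(\iota(d))=P(d/z)\qquad\text{for all }d\in E.
\]

Let $\G:=E\times B$ and let $\rho$ be the first projection. If $z\neq0$, give $(z,b)\in\G$ the color $(\chi(z),\Lambda_z(b))$. Use one more color for the points with $z=0$. This is a finite coloring. Apply Theorem~\ref{thm:C} with $V_d:=dV$ to the $2r$ polynomial maps
\[
d\mapsto(-\theta_jd,\,0),\qquad d\mapsto(-\theta_jd,\,\iota(d))\qquad(1\leq j\leq r).
\]
We obtain $d\neq0$ and $(z,b)\in\G$ such that $\xi:=z/d$ lies in $V$ and all the points
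\[
(z_j,\,b),\qquad(z_j,\,b+\iota(d)),\qquad\text{where }z_j:=d(\xi-\theta_j)\neq0,
\]
have the same color.

The first components of the colors show that $\chi(z_j)$ does not depend on $j$. Hence neither does $\chi(\xi-\theta_j)$. The second components give $\Lambda_{z_j}(b)=\Lambda_{z_j}(b+\iota(d))$, so that
\[
0=\Lambda_{z_j}(\iota(d))=P(d/z_j)=P\big(1/(\xi-\theta_j)\big).\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:proof}

We begin with the observation that links wild covers to polynomial maps. Note that a finite extension of a small field is small. In characteristic $p$ we write $\wp(y):=y^p-y$.

\begin{Lemma}\label{lem:wild}
Let $M$ be a small field of characteristic $p>0$. For $1\leq i\leq s$ let $f_i\in M[u,y_1,\ldots,y_{i-1}]$ be a polynomial without constant term. Then there is a polynomial map $P$ from $M$ to a finite abelian group, with $P(0)=0$, such that the system
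\begin{equation}\label{eq:tower}
\wp(y_i)=f_i(u,y_1,\ldots,y_{i-1})\qquad(1\leq i\leq s)
\end{equation}
has a solution in $M^s$ for every $u\in M$ with $P(u)=0$.
\end{Lemma}

\begin{proof}
Inside a separable closure, put $N_0:=M$ and $N_i:=N_{i-1}(\wp^{-1}N_{i-1})$. Each $N_i$ is Galois over $M$. It is finite over $M$ by induction, because the small field $N_{i-1}$ has only finitely many cyclic extensions of degree $p$.

The map $\wp\colon\wp^{-1}N_{i-1}\to N_{i-1}$ is $\Fp$-linear and surjective, so it has an $\Fp$-linear section $\varsigma_i$. Define recursively
\[
y_i(u):=\varsigma_i\big(f_i(u,y_1(u),\ldots,y_{i-1}(u))\big)\in N_i.
\]
Each $y_i\colon M\to N_s$ is a polynomial map with $y_i(0)=0$, and $(y_1(u),\ldots,y_s(u))$ solves \eqref{eq:tower}. Choose an $\Fp$-linear map $\lambda\colon N_s\to\Fp$ that is the identity on $\Fp$, and let
\[
P(u):=\Big(\lambda\big(\sigma y_i(u)-y_i(u)\big)\Big)_{1\leq i\leq s,\ \sigma\in\Gal(N_s/M)}.
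\]
This is a polynomial map to a finite-dimensional $\Fp$-vector space, and $P(0)=0$.

Suppose that $P(u)=0$ and that $y_1(u),\ldots,y_{i-1}(u)\in M$. Then $\wp(y_i(u))\in M$, so $\sigma y_i(u)-y_i(u)\in\Fp$ for every $\sigma$. This difference equals its image under $\lambda$, which is $0$. Hence $y_i(u)\in M$, and the lemma follows by induction on $i$.
\end{proof}

\subsection*{The setting}

For the rest of the paper, $K$ and $A$ are as in Theorem~\ref{thm:B}, $k:=\overline K$, and $\psi\colon C\to A_k$ is a non-constant morphism from an admissible curve.

We may assume that $K$ is perfect. Indeed, passing to the perfect closure does not change the absolute Galois group. It does not change the rank either: multiplication by $p^e$ factors through the $e$-th relative Frobenius morphism, so $p^eA(K^{1/p^e})\subset A(K)$.

Next we put the cover into a normal form. After a change of the coordinate $x$, all branch points of the fields in Definition~\ref{def:adm} lie among distinct points $\theta_1,\ldots,\theta_r\in k$, with $r\geq1$. By Kummer theory we may enlarge $L_0$ to
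\begin{equation}\label{eq:kummer}
L_0=k(x)\Big(\Big(\frac{x-\theta_j}{x-\theta_1}\Big)^{1/m}:1\leq j\leq r\Big),
\end{equation}
where $m$ is not divisible by the characteristic. By taking composita and allowing trivial extensions, we may assume that the remaining fields are $L_1,\ldots,L_r$, with $L_j$ unramified outside $\theta_j$. In characteristic zero they are all trivial.

Put $u_j:=1/(x-\theta_j)$. The integral closure of $k[u_j]$ in $L_j$ is obtained by a tower of \'etale $\Z/p\Z$-covers of affine curves. Each such cover is given by an Artin--Schreier equation whose right-hand side is a regular function. So the integral closure is generated by elements $y_{j,1},y_{j,2},\ldots$ subject to a system of the form \eqref{eq:tower}, with $u=u_j$. After subtracting from each $y_{j,i}$ its value at a fixed point above $u_j=0$, the right-hand sides have no constant terms.

Replacing $C$ by a cover, we may assume that $k(C)=L_0L_1\cdots L_r$. Let $\pi\colon C\to\PP^1$ be the map given by $x$, and let $G$ be its Galois group. Then $\pi$ is \'etale over $U:=\Aff^1\setminus\{\theta_1,\ldots,\theta_r\}$.

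Fix a finite Galois extension $M/K$ that is large enough for the following to hold:
\begin{enumerate}
\item[(i)] $M$ contains the $\theta_j$, the $m$-th roots of unity and the coefficients of the systems \eqref{eq:tower};
\item[(ii)] $C$, $\pi$, $\psi$ and the action of $G$ are defined over $M$;
\item[(iii)] $M(C)$ is the compositum of Galois extensions $L_0',\ldots,L_r'$ of $M(x)$, where $L_0'$ is generated by the radicals in \eqref{eq:kummer} and $L_j'$ is generated by the $y_{j,i}$.
\end{enumerate}
These conditions involve only finitely many elements of $k$, so such an $M$ exists.

Call a subfield $K_0\subset K$ a \textbf{base field} if it is infinite and finitely generated, $A$ is defined over it, and there is a finite Galois extension $M_0/K_0$ inside $M$ such that
\begin{itemize}
\item restriction is an isomorphism from $\Gamma:=\Gal(M/K)$ onto $\Gal(M_0/K_0)$;
\item the $\theta_j$ and the objects in (ii) are defined over $M_0$.
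\end{itemize}
Every finite subset of $K$ lies in a base field. To see this, write $M=K(\omega)$ and take $M_0=K_0(\omega)$. It suffices that $K_0$ contain the coefficients of the minimal polynomial of $\omega$, and the coordinates in the basis $1,\omega,\omega^2,\ldots$ of finitely many elements of $M$, including the conjugates of $\omega$. We can take $K_0$ infinite because $K$ is not locally finite.

\subsection*{Split fibers}

The following lemma is the only place where we use that $K$ is small.

\begin{Lemma}\label{lem:split}
Let $K_0$ be a base field and let $\HH$ be the Hilbert filter of $M_0/K_0$. Every $V\in\HH$ contains a point $\xi\in U(M_0)$ such that all points of $\pi^{-1}(\xi)$ are rational over $M$.
\end{Lemma}

\begin{proof}
Since $M$ is small and contains the $m$-th roots of unity, the group $M^\times/(M^\times)^m$ is finite. Let $\chi$ be the natural map from $M_0^\times$ to this group. In positive characteristic, apply Lemma~\ref{lem:wild} over $M$ to each of the $r$ systems \eqref{eq:tower}. Let $P$ be the restriction to $M_0$ of the tuple of the resulting polynomial maps. In characteristic zero take $P=0$.

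By Lemma~\ref{lem:filter}(c) we can apply Proposition~\ref{prop:values} with $E=M_0$. Let $\xi\in V$ be the element that it provides. Every ratio $(\xi-\theta_j)/(\xi-\theta_1)$ is a non-zero $m$-th power in $M$, so the place $x=\xi$ of $M(x)$ splits completely in $L_0'$.

For $j\geq1$, the $j$-th system has a solution over $M$ at $u_j=1/(\xi-\theta_j)$. This system defines an \'etale algebra over $M[u_j]$, so $L_j'$ has an unramified place of degree one above $x=\xi$. Since $L_j'$ is Galois over $M(x)$, the place $x=\xi$ splits completely in $L_j'$. It therefore splits completely in the compositum $M(C)$.
\end{proof}

\subsection*{Points of infinite order}

There is an element $g\in G$ for which
\[
\varphi:=\psi\circ g-\psi\colon C\to A
\]
is non-constant. Otherwise $\sum_{g\in G}\psi\circ g$ would differ from $|G|\psi$ by a constant. This sum factors through $C/G=\PP^1$, so it is constant, and then $\psi$ would be constant too. We fix such a $g$.

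\begin{Lemma}\label{lem:neron}
Let $K_0$ be a base field and let $\HH$ be the Hilbert filter of $M_0/K_0$. There is a set $V\in\HH$, contained in $U(M_0)$, such that $\varphi(y)$ has infinite order for every $\xi\in V$ and every $y\in\pi^{-1}(\xi)$.
\end{Lemma}

\begin{proof}
The group $A(M_0(C))$ is finitely generated by the Lang--N\'eron theorem \cite[Chapter 6]{Lan83}. Its element $\varphi$ has infinite order, because it is non-constant. So there is a prime $\ell$, different from the characteristic, such that $A(M_0(C))$ has no element of order $\ell$ and $\varphi\notin\ell A(M_0(C))$.

Consider the following finite \'etale cover of $C$, defined over $M_0$:
\[
\mathcal Z:=\big(C\times(A[\ell]\setminus\{0\})\big)\ \sqcup\ \{(y,a)\in C\times A:\ell a=\varphi(y)\}.
\]
By the choice of $\ell$ it has no section. So each of its connected components has degree at least $2$ over $C$. Above $U$, each component is a connected finite \'etale cover of $U$ of degree at least $2|G|$. Let $V$ be the set of those $\xi\in U(M_0)$ over which all these covers have connected fibers. Then $V\in\HH$ by Lemma~\ref{lem:filter}(a).

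Let $\xi\in V$ and $y\in\pi^{-1}(\xi)$, and put $F:=M_0(y)$. We have $[F:M_0]\leq|G|$, whereas every point of $\mathcal Z$ above $\xi$ has degree at least $2|G|$ over $M_0$. Hence $\mathcal Z$ has no $F$-point above $y$. In other words, $A(F)$ has no element of order $\ell$ and $\varphi(y)\notin\ell A(F)$. In a group without elements of order $\ell$, every torsion element is divisible by $\ell$. So $\varphi(y)$ has infinite order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that $A(K)\otimes\Q$ has finite dimension. Choose a base field $K_0$ over which a finite spanning set of points is defined. Then
\begin{equation}\label{eq:multiple}
\text{every point of $A(K)$ has a multiple by a positive integer in $A(K_0)$.}
\end{equation}

Let $\HH$ be the Hilbert filter of $M_0/K_0$. Let $V_1\in\HH$ be the set given by Lemma~\ref{lem:neron}. Let $V_2\in\HH$ be the set given by Lemma~\ref{lem:filter}(b) for the cover $\pi^{-1}(U)\to U$. By Lemma~\ref{lem:split} there are $\xi\in V_1\cap V_2$ and $y\in C(M)$ with $\pi(y)=\xi$.

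For $\sigma\in\Gamma$, the conjugates $\sigma C$, $\sigma\pi$ and $\sigma\psi\colon\sigma C\to A$ are defined over $M_0$. The point $y_\sigma:=\sigma(y)\in(\sigma C)(M)$ lies in the \'etale fiber $(\sigma\pi)^{-1}(\sigma\xi)$, so it is separable algebraic over $M_0$. Consider the trace
\[
R:=\sum_{\sigma\in\Gamma}\sigma\big(\psi(y)\big)=\sum_{\sigma\in\Gamma}(\sigma\psi)(y_\sigma)\in A(K).
\]
The second expression shows that $R$ is also separable algebraic over $M_0$.

Since $\xi\in V_2$, the absolute Galois group of $M_0$ acts transitively on the geometric points of $\prod_\sigma(\sigma\pi)^{-1}(\sigma\xi)$. So it has an element $\tau$ with
\[
\tau y=gy\qquad\text{and}\qquad\tau y_\sigma=y_\sigma\quad\text{for all }\sigma\neq1.
\]
The morphisms $\sigma\psi$ commute with $\tau$, and therefore
\[
\tau R-R=\psi(gy)-\psi(y)=\varphi(y).
\]
By \eqref{eq:multiple} there is an integer $n\geq1$ with $nR\in A(K_0)$. Then $\tau$ fixes $nR$, so $n\varphi(y)=0$. This contradicts $\xi\in V_1$.
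\end{proof}

\end{document}
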